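\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ex}{ex}

\title{Bi-Lipschitz embeddings of graphs into the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The line distortion of a graph is the least distortion of a bi-Lipschitz embedding of its path metric into $\RR$. We give a deterministic polynomial-time algorithm that embeds every unweighted graph of line distortion $c$ into $\RR$ with distortion $O(c\log^5(2c))$, improving the bound $O(c^2)$ of B\u{a}doiu et al. The approximation ratio for graphs with $n$ vertices thereby drops from $O(\sqrt n)$ to $O(\log^5 n)$.
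\end{abstract}

\maketitle

\section{Introduction}

By a \textit{graph} we mean a finite, connected, unweighted graph $G$ with at least two vertices. We write $V$ for its vertex set, $n$ for the number of vertices, and $d$ for its path metric. We show that an embedding of $(V,d)$ into the real line with nearly the least possible distortion can be computed efficiently.

\begin{definition}
The \textit{line distortion} $c(G)$ is the least $c$ for which there is a map $\varphi\colon V\to\RR$ such that
\begin{equation}\label{eq:bilip}
d(x,x')\le |\varphi(x)-\varphi(x')|\le c\,d(x,x')\quad\text{for all }x,x'\in V.
\end{equation}
\end{definition}

One always has $1\le c(G)\le 2n$, and cycles show that the upper bound has the right order. The interesting problem is therefore to compete with the best embedding of the given graph. We refer to \cite{IMS} for a survey of problems of this kind. Our main result is the following.

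\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a graph $G$, produces a bi-Lipschitz embedding of $G$ into $\RR$ with distortion at most
$$C\,c(G)\log^5(2c(G)),$$
where $C$ is an absolute constant.
\end{theorem}

In particular, $c(G)$ can be approximated within a factor $O(\log^5 n)$. The approximability of $c(G)$ was studied by B\u{a}doiu, Dhamdhere, Gupta, Rabinovich, R\"acke, Ravi and Sidiropoulos \cite{BDG}. They gave an algorithm with distortion $O(c(G)^2)$, which leads to the approximation ratio $O(\sqrt n)$, and they showed that approximation within some constant factor is NP-hard. As far as we know, their ratio has not been improved since, and it has remained open whether a ratio $n^{o(1)}$ is possible, even for trees. Theorem \ref{thm:main} settles this question. We do not claim that the exponent $5$ is optimal, and we do not decide whether a constant ratio is possible.

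Better guarantees were known under two kinds of restriction. The first is on the graph. For trees, \cite{BDG} obtains distortion $O(c^{3/2}\sqrt{\log c})$ with $c=c(G)$, and a ratio of $n^{1/3}$ up to logarithmic factors. Constant ratios are known for graphs of bounded path-length \cite{DKL}. The second is on the distortion. One can decide whether $c(G)\le c$ in time $2^{O(c\log c)}n^{O(1)}$ \cite{FFL}, and this dependence on $c$ is optimal under the Exponential Time Hypothesis \cite{LMS}; see \cite{NR} for related algorithms for general metrics. For the neighboring bandwidth problem, in which the vertices need only go to distinct integers, a polylogarithmic ratio goes back to Feige \cite{Feige}. The additional difficulty here is that vertices placed next to each other must be separated by their full distance in $G$.

Our proof bears some resemblance to that of the embedding theorem for quasiconformal trees of David, Eriksson-Bique and Vellis \cite{DEV}. They cut a tree into pieces of all sizes and give each piece a Lipschitz map that is constant on every component of its complement. They add these maps after a greedy coloring has sent nearby pieces to orthogonal subspaces. We also assemble the embedding from maps that vary on one part of the space and are constant on either side of it, which we call \textit{gates}. The line has no spare directions. We combine our maps by maxima and minima, after the greedy choice of a translation.

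Several ingredients are borrowed. That the graph lies close to a single geodesic is the starting point of \cite{BDG}. The telescoping of volume ratios in Lemma \ref{lem:mass} is that of \cite{CKR,FRT}. The linear program and the ball-growing argument in Lemma \ref{lem:balanced} follow \cite{LR,ENRS}. Choosing translations by averaging a potential is a version of the random delays of \cite{LMR}, derandomized as in \cite{Rag}.

The main new step is a recursion that turns a bound on average into a bound at every point. We think of an embedding as a tour of the graph, divided into rounds. Linear programming finds ways to sweep across the graph whose rounds are short on average, but single rounds may be far too long. We show that the expensive parts of a sweep can be cut out and rearranged, and that these repairs can be translated so that they rarely occur at the same time.

The restriction to unweighted graphs cannot be dropped. For weighted trees, approximating the line distortion within some fixed positive power of $n$ is NP-hard \cite{BCIS}. The following example shows why the two obstructions behind the bound $O(c(G)^2)$, the size of balls and the distance from a geodesic, are not enough for our purpose.

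\begin{example}
Let $G$ consist of $k\ge 8$ paths of length $k$ with a common endpoint $o$. Every ball of radius $r$ has at most $kr+1$ vertices, and every vertex is within distance $k$ of any geodesic through $o$. These obstructions only give a lower bound of order $k$ for $c(G)$.

Suppose that $\varphi$ satisfies \eqref{eq:bilip} and $\varphi(o)=0$. The images of the $k$ leaves are $2k$-separated, so after a reflection at least $k/4$ of them exceed $k^2/4$. Each of the corresponding paths has a vertex mapped into $[k^2/4,k^2/4+c]$. These vertices are at distance at least $k^2/(4c)$ from $o$, and so at least $k^2/(2c)$ from each other. Hence $(k/4-1)k^2/(2c)\le c$, and $c(G)$ is at least a constant multiple of $k^{3/2}$.
\end{example}

\subsection{Outline of the paper}
Notation and standing assumptions are fixed in Section \ref{sec:prelim}. Section \ref{sec:decomposition} introduces a mass that measures the cost of visiting a set of vertices, and uses it to decompose the graph. In Section \ref{sec:embedding} we construct the local maps, join them, and prove Theorem \ref{thm:main}.

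\section{Preliminaries}\label{sec:prelim}

\subsection{Metric spaces and mappings}
We write $B(x,r)$ for the closed ball in $(V,d)$, and $|X|$ for the cardinality of $X$. The \textit{distortion} of an injective map is the product of its Lipschitz constant and that of its inverse.

Let $S\subseteq V$. A function $f\colon S\to\RR$ is \textit{short} if $|f(x)-f(x')|\le1$ for every edge $xx'$ with both ends in $S$. Edges leaving $S$ impose no condition. Restrictions, maxima, minima and integer parts of short functions are short. So is the median $\med(f_1,f_2,f_3)$ of three short functions. A short integer-valued function on a connected set takes every integer value between its minimum and its maximum. We call the sets $f^{-1}(t)$ the \textit{fibers} of $f$.

\subsection{Graphs}
From now until the last paragraph of the paper, we fix a graph $G$, an integer $c$, and a map $\varphi$ satisfying \eqref{eq:bilip}. Put $\lambda=\lceil\log_2c\rceil$, let $L$ be the least power of $2$ with $L\ge2^{24}\lambda$, and set
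$$\theta=cL,\qquad \Theta=cL^2,\qquad \Lambda=cL^4,\qquad K=cL^5.$$
There is an absolute constant $c_0\ge3$ such that $c\ge10L^5$ whenever $c\ge c_0$. We assume that $c_0\le c\le c_0+2n$. No attempt has been made to keep the numerical constants small.

Let $v_0$ and $v_1$ be the vertices at which $\varphi$ is smallest and largest. Let $P$ be a geodesic from $v_0$ to $v_1$, and put $h(x)=d(v_0,x)$. A set $X\subseteq V$ is \textit{narrow} if $h(X)$ lies in an interval of length $K$.

When we say that an object \textit{can be found}, we mean by a deterministic algorithm that runs in time polynomial in $n$ and is given $G$, $c$, $v_0$ and $P$. The algorithm is not given $\varphi$, which serves only to prove that certain linear programs are feasible. All the programs have polynomial size and rational data, so they can be solved in polynomial time \cite{Kha}. Maxima, minima and diameters in their constraints are expressed by auxiliary variables in the usual way.

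\begin{lemma}\label{lem:basic}
The graph $G$ has the following properties.
\begin{enumerate}[(i)]
\item $|B(x,r)|\le2cr+1$ for all $x\in V$ and $r\ge0$.
\item Every vertex is within distance $c/2$ of $P$.
\item If $h(x')>h(x)+c/2$, then $\varphi(x')>\varphi(x)$.
\item Every nonempty narrow set lies within distance $c/2$ of a subpath of $P$ with at most $K+c$ edges. In particular, its diameter is at most $2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $B(x,r)$ is a $1$-separated subset of an interval of length $2cr$, which gives (i).

Suppose that $\varphi(x')\le\varphi(x)$, and consider any geodesic from $v_0$ to $x$. Along it, $\varphi$ moves from $\min\varphi$ to $\varphi(x)$ in steps of size at most $c$. Some vertex $z$ on it therefore has $d(z,x')\le|\varphi(z)-\varphi(x')|\le c/2$. Taking $x=v_1$ gives (ii). In general we get $h(x')\le h(z)+c/2\le h(x)+c/2$, which gives (iii).

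Finally, (iv) follows from (ii), because $h$ is $1$-Lipschitz and parametrizes $P$ by arc length.
\end{proof}

We will mostly use $\varphi$ through the function
$$f_*=\lfloor\varphi/c\rfloor\colon V\to\ZZ.$$
It is short. Each of its fibers lies on a walk of length at most $c$, obtained by visiting the vertices of the fiber in increasing order of $\varphi$.

\section{Decomposing the graph}\label{sec:decomposition}

Our goal is a short function $f\colon V\to\ZZ$ whose fibers can be visited by walks of length $O(K)$. The length of the shortest such walk is awkward to optimize, so we first replace it by a weighted count of pieces.

For $\rho\in\{0,1,\dots,c\}$ and $z\in V$, define
$$a_{\rho,z}(x)=\begin{cases}1/|B(x,\rho)|&\text{if }d(x,z)\le\rho,\\0&\text{otherwise.}\end{cases}$$
Let $s_1<\dots<s_k$ be the positive values of $a_{\rho,z}$, and put $s_0=0$. Each connected component $Q$ of the subgraph induced on $\{a_{\rho,z}\ge s_i\}$, for $1\le i\le k$, is called a \textit{piece of radius $\rho$}. It is given the weight $w(Q)=s_i-s_{i-1}$. Pieces arising from different triples $(\rho,z,i)$ are regarded as different.

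There are polynomially many pieces. A piece of radius $\rho$ has diameter at most $2\rho$. The pieces of radius $\rho$ containing a given vertex $x$ have total weight $\sum_za_{\rho,z}(x)=1$. The pieces of radius $0$ are the single vertices, each with weight $1$.

The \textit{mass} of a set $X\subseteq V$ is
$$M(X)=\sum_{Q\cap X\ne\emptyset}w(Q).$$
It is monotone and subadditive, and $|X|\le M(X)\le(c+1)|X|$. We call $X$ \textit{small} if $M(X)\le c^4$.

\begin{lemma}\label{lem:mass}
The mass has the following properties.
\begin{enumerate}[(i)]
\item Every narrow set is small.
\item Every fiber of $f_*$ has mass at most $\theta$.
\item For every nonempty narrow set $X$, one can find a subtree of $G$ that contains $X$ and has at most $2M(X)+2K$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}, a narrow set has at most $4cK+1\le5cK$ vertices. Its mass is at most $10c^2K=10c^3L^5\le c^4$. This proves (i).

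For (ii), let $xx'$ be an edge and let $\rho\ge1$. The balls $B(x,\rho)$ and $B(x',\rho)$ both contain $B(x,\rho-1)$ and are both contained in $B(x,\rho+1)$. Hence
$$\sum_z|a_{\rho,z}(x)-a_{\rho,z}(x')|\le2-2\frac{|B(x,\rho-1)|}{|B(x,\rho+1)|}\le2\ln\frac{|B(x,\rho+1)|}{|B(x,\rho-1)|}.$$
For $\rho=0$ the left side equals $2$. Since $|B(x,c+1)|\le c^3$, summing over $\rho$ gives
\begin{equation}\label{eq:edge}
\sum_{\rho,z}|a_{\rho,z}(x)-a_{\rho,z}(x')|\le2+4\ln(c^3)\le11\lambda.
\end{equation}
If a piece arising from $(\rho,z,i)$ contains $x$ but not $x'$, then $a_{\rho,z}(x')<s_i\le a_{\rho,z}(x)$. The total weight of the pieces containing $x$ but not $x'$ is therefore at most the left side of \eqref{eq:edge}. A piece that meets a walk either contains its first vertex or is entered along one of its edges. So a walk of length at most $c$ has mass at most $c+1+11c\lambda\le\theta$.

For (iii), list $X$ as $x_1,x_2,\dots$ in any order. Let $r_i$ be the distance from $x_i$ to the earlier points, with $r_1=\infty$. Start with the subpath of $P$ given by Lemma \ref{lem:basic}(iv). Add a geodesic from $x_i$ to a nearest earlier point if $r_i\le c$, and a shortest path from $x_i$ to the subpath otherwise. The result is connected, and the number of added edges is at most
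$$\sum_i\min(r_i,c)=\sum_{k=1}^c|\{i:r_i\ge k\}|.$$
The points with $r_i\ge k$ are at distance at least $k$ from each other, so no piece of radius $\rho=\lfloor(k-1)/2\rfloor$ contains two of them. Their number is thus at most the total weight of the pieces of radius $\rho$ that meet $X$. Each $\rho$ occurs for at most two values of $k$, so at most $2M(X)$ edges were added. Now take a spanning tree.
\end{proof}

For $y\colon S\to\RR$, put
$$\Var_S(y)=\sum_{Q\cap S\ne\emptyset}w(Q)\diam y(Q\cap S).$$
For integers $t$ and $\ell\ge1$, let $y_{t,\ell}=\med(0,f_*-t,\ell)$. This function is short, and for every $S\subseteq V$ we have
\begin{equation}\label{eq:var}
\Var_S(y_{t,\ell})\le\theta\ell.
\end{equation}
Indeed, since a piece $Q$ is connected, $\diam y_{t,\ell}(Q)$ is at most the number of $t'\in\{t,\dots,t+\ell-1\}$ for which $Q$ meets $f_*^{-1}(t')$. So \eqref{eq:var} follows from Lemma \ref{lem:mass}(ii).

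We will cut sets along ranges of values of short functions. Given a short function $g\colon S\to\ZZ$ and an integer $s$, let $\nu(s)$ be the total weight of the pieces $Q$ that meet $S$ and satisfy
$$\min g(Q\cap S)\le s\le\max g(Q\cap S).$$
For a finite set $R\subseteq\ZZ$, put $\nu(R)=\sum_{s\in R}\nu(s)$.

\begin{definition}
A \textit{band} is a triple $(S,g,R)$, where $S$ is small, $g\colon S\to\ZZ$ is short, and $R$ consists of $r$ consecutive integers, with $r$ a power of $2$ and $L\le r\le c^4$. Its \textit{sides} are
$$S^-=\{x\in S:g(x)\le\max R\},\qquad S^+=\{x\in S:g(x)\ge\min R\}.$$
The band is \textit{thin} if $\nu(R)\le\Theta r/2$. It has \textit{scale $m$} if
\begin{equation}\label{eq:scale}
\frac{m}{2\Theta L}<r\le\frac{m}{\Theta L}.
\end{equation}
\end{definition}

Clearly $M(g^{-1}(s))\le\nu(s)$. A piece that meets both sides is counted in $\nu(s)$ for some $s\in R$. Therefore
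\begin{equation}\label{eq:overlap}
M(g^{-1}(R))\le\nu(R),\qquad M(S^-)+M(S^+)\le M(S)+\nu(R).
\end{equation}
We also note that \eqref{eq:scale} implies $m/\Lambda<2r/L$.

\begin{lemma}\label{lem:band}
Let $\Lambda\le m\le c^4$, and let $S$ be small with $M(S)\le13m$. Suppose that we are given a short function $y\colon S\to\RR$ with $\Var_S(y)\le m$, and a number $\Delta\ge m/(2^{12}\theta\lambda)$. Then one can find a thin band $(S,\lfloor y\rfloor,R)$ of scale $m$ with $R\subseteq[1,\Delta-1]$.
\end{lemma}

\begin{proof}
Let $r$ be the power of $2$ satisfying \eqref{eq:scale}. Then $r\ge L$ because $m\ge\Lambda$, and $r\le m/(\theta L^2)\le\Delta/8$. So $[1,\Delta-1]$ contains at least $\Delta/(2r)$ disjoint ranges of $r$ consecutive integers.

For $g=\lfloor y\rfloor$, a piece $Q$ is counted in $\nu(s)$ for at most $\diam y(Q\cap S)+2$ values of $s$. Thus $\sum_s\nu(s)\le m+2M(S)\le27m$, and one of the ranges has
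$$\nu(R)\le54mr/\Delta\le54\cdot2^{12}\theta\lambda r\le\Theta r/2.\qedhere$$
\end{proof}

The next two lemmas provide thin bands that divide a set evenly, or that cut off a light part around a prescribed subset.

\begin{lemma}\label{lem:balanced}
Let $S$ be small, with $m=M(S)\ge\Lambda$. One can find a thin band $(S,g,R)$ of scale $m$ such that
$$m/20\le M(S^\pm)\le0.96\,m\quad\text{and}\quad M(S^-)+M(S^+)\le(1+1/L)m.$$
\end{lemma}

\begin{proof}
For each piece $Q$ meeting $S$, choose a point of $Q\cap S$ and place the weight $w(Q)$ there. This defines a measure $\mu$ on $S$ with $\mu(S)=m$ and $|X|\le\mu(X)\le M(X)$ for all $X\subseteq S$.

Let $\ell=\lfloor m/(4\theta)\rfloor$. Consider the linear program that asks for a pseudometric $\delta\le\ell$ on $S$, with $\delta(x,x')\le1$ for every edge $xx'$ in $S$, such that
\begin{gather*}
\sum_{x'\in S}\mu(\{x'\})\delta(x,x')\ge m\ell/4\quad\text{for all }x\in S,\\
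\sum_{Q\cap S\ne\emptyset}w(Q)\diam_\delta(Q\cap S)\le\theta\ell.
\end{gather*}
To see that it is feasible, let $t$ be the least integer with $\mu(\{f_*\le t\})\ge m/4$. By Lemma \ref{lem:mass}(ii), $\mu(\{f_*<t+\ell\})\le m/4+\theta\ell\le m/2$. So $y_{t,\ell}$ takes each of the values $0$ and $\ell$ on a set of measure at least $m/4$. Together with \eqref{eq:var}, this shows that $|y_{t,\ell}(x)-y_{t,\ell}(x')|$ is a solution.

Fix any solution $\delta$. Since $\delta\le\ell$, the first displayed constraint forces every $\delta$-ball of radius $\ell/8$ to have measure at most $6m/7$. Put $\Delta=\ell/(480\lambda)$, so that $\Delta\ge m/(2^{12}\theta\lambda)$.

We now remove balls from $S$ until nothing remains. Pick a remaining point $x$, and let $D_i$ be the set of remaining points within $\delta$-distance $i\Delta$ of $x$. Since $\mu(D_0)\ge1$ and $1.05^{60\lambda}>16^\lambda\ge m$, there is $i\le60\lambda$ with $\mu(D_{i+1})\le1.05\,\mu(D_i)$. Call $D_i$ a cluster, and remove $D_{i+1}$.

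Distinct clusters are more than $\Delta$ apart. Each has measure at most $6m/7$, and their total measure is at least $0.95m$. Let $A$ be a cluster of measure at least $m/20$ if there is one. Otherwise let $A$ be a union of clusters with measure between $m/20$ and $m/10$. In both cases the union $A'$ of the other clusters has measure at least $m/20$.

The function $y=\delta(\cdot,A)$ is short and has $\Var_S(y)\le\theta\ell\le m$. It vanishes on $A$ and exceeds $\Delta$ on $A'$. Lemma \ref{lem:band} gives a thin band of scale $m$ with $A\subseteq S^-$ and $A'\subseteq S^+$. Hence $M(S^\pm)\ge m/20$. By \eqref{eq:scale} and \eqref{eq:overlap}, $M(S^-)+M(S^+)\le(1+1/L)m$. These two bounds give $M(S^\pm)\le0.96m$.
\end{proof}

\begin{lemma}\label{lem:rooted}
Let $S$ be small, with $m=M(S)\ge\Lambda$, and let $Y\subseteq S$. Suppose that there is an integer $t$ such that $f_*\le t$ on $Y$ and $M(\{x\in S:f_*(x)\le t\})\le m/16$. Then, without knowing $t$, one can find a thin band $(S,g,R)$ of scale $m$ such that $g<\min R$ on $Y$ and $M(S^-)\le m/4$.
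\end{lemma}

\begin{proof}
Let $\ell=\lfloor m/(16\theta)\rfloor$. Consider the linear program that asks for a short function $y\colon S\to[0,\ell]$, vanishing on $Y$, with
$$\Var_S(y)\le\theta\ell\quad\text{and}\quad\sum_{Q\cap S\ne\emptyset}w(Q)\bigl(\ell-\min y(Q\cap S)\bigr)\le\ell m/8.$$
The function $y_{t,\ell}$ is a solution, by \eqref{eq:var} and because the subset of $S$ on which $y_{t,\ell}<\ell$ has mass at most $m/16+\theta\ell\le m/8$.

For any solution, the last constraint gives $M(\{y\le\ell/2\})\le m/4$. Apply Lemma \ref{lem:band} with $\Delta=\ell/2$. The side $S^-$ of the resulting band is contained in $\{y<\ell/2\}$.
\end{proof}

The last proof used only that $f_*$ is short and has fibers of mass at most $\theta$. Lemma \ref{lem:rooted} therefore also holds with $-f_*$ in place of $f_*$.

It remains to divide the whole graph into narrow sets. For the rest of this section, assume that $h$ takes at least $\Lambda$ values. Divide these values into consecutive ranges, each with at least $\Lambda$ and fewer than $2\Lambda$ elements. Let $V_1,\dots,V_N$ be their preimages in increasing order, and let $V_j=\emptyset$ for all other integers $j$. Put $m_j=M(V_j)$. Then $\Lambda\le m_j\le c^4$ for $1\le j\le N$. By Lemma \ref{lem:basic}(iii),
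\begin{equation}\label{eq:order}
f_*(x)\le f_*(x')\quad\text{whenever }x\in V_i,\ x'\in V_j\text{ and }j\ge i+2.
\end{equation}

Call $a\in\{1,\dots,N\}$ \textit{dominant} if $m_j\le2^{|j-a|}m_a$ for all $j$. Choose a maximal family $a_1<\dots<a_k$ of dominant indices that differ pairwise by at least $5$, and call its members \textit{anchors}. The \textit{collar} of an anchor $a$ is
$$C_a=V_{a-2}\cup\dots\cup V_{a+2}.$$
The collars are disjoint, and $M(C_a)\le13m_a$. With $a_0=-\infty$ and $a_{k+1}=\infty$, define the \textit{blocks}
$$U_p=\bigcup_{a_p-2\le j\le a_{p+1}+2}V_j,\qquad 0\le p\le k.$$
The anchors of $U_p$ are those of $a_p$ and $a_{p+1}$ that are finite.

\begin{lemma}\label{lem:blocks}
There is at least one anchor, and the following hold.
\begin{enumerate}[(i)]
\item $M(U_p)\le2^{11}\max m_a$, where $a$ ranges over the anchors of $U_p$.
\item The union of two consecutive blocks is narrow.
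\item For each anchor $a$, one can find a thin band $(C_a,g,R)$ of scale $m_a$ such that $g<\min R$ on $V_{a-2}$ and $g>\max R$ on $V_{a+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j\in\{1,\dots,N\}$, and choose $i$ to maximize $2^{-|i-j|}m_i$. The triangle inequality shows that $i$ is dominant, so anchors exist. Moreover, $m_j\le2^{-|i-j|}m_i$. By maximality there is an anchor $b$ with $|b-i|\le4$, and so $m_j\le2^{8-|j-b|}m_b$.

Suppose that $a_p\le j\le a_{p+1}$. One of the anchors $a$ of $U_p$ lies between $j$ and $b$, possibly at an endpoint. It satisfies $m_b\le2^{|b-a|}m_a$. Hence
\begin{equation}\label{eq:decay}
m_j\le2^{8-|j-a|}m_a\quad\text{for some anchor $a$ of $U_p$}.
\end{equation}
Summing \eqref{eq:decay} over these $j$ gives at most $2^{10}\max m_a$. The at most four remaining sets $V_j\subseteq U_p$ contribute at most $12\max m_a$. This proves (i).

Since $m_j\ge1$ and $m_a\le2^{4\lambda}$, \eqref{eq:decay} also gives $|j-a|\le4\lambda+8$. A block thus consists of at most $8\lambda+22\le30\lambda$ nonempty sets $V_j$. On two consecutive blocks, $h$ varies by at most $120\lambda\Lambda\le K$. This proves (ii).

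For (iii), let $\ell=\lfloor m_a/(2\theta)\rfloor$. Consider the linear program that asks for a short function $y\colon C_a\to[0,\ell]$ with $y=0$ on $V_{a-2}$, $y=\ell$ on $V_{a+2}$, and $\Var_{C_a}(y)\le\theta\ell$. By Lemma \ref{lem:mass}(ii), $f_*$ takes at least $m_a/\theta\ge\ell+1$ values on $V_a$. Let $t$ be the least of them. By \eqref{eq:var} and \eqref{eq:order}, $y_{t,\ell}$ is a solution. Apply Lemma \ref{lem:band} to any solution, with $m=m_a$ and $\Delta=\ell$.
\end{proof}

\section{Construction of the embedding and proof of Theorem \ref{thm:main}}\label{sec:embedding}

We first construct short functions on small sets whose fibers have mass at most $K$. A bound on the largest fiber would deteriorate each time two functions are combined, so we keep track of a sum instead. For $X\subseteq V$, let
$$\omega(X)=\bigl(1+M(X)/K\bigr)^L\ge1.$$
The function $\omega$ is monotone. Since $M$ is subadditive and $K=\Lambda L$, we have
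\begin{align}
&\omega(X\cup X')\le\omega(X)\,\omega(X'),\label{eq:submult}\\
&\omega(X)\le1+2M(X)/\Lambda\le3\quad\text{if }M(X)\le\Lambda,\label{eq:linear}\\
&M(X)\le K\quad\text{if }\omega(X)\le200c^4.\label{eq:pointwise}
\end{align}
The last statement holds because $200c^4\le2^L$.

\begin{definition}
A \textit{layout} of $S$ of \textit{length} $T$ is a short function $F\colon S\to\{1,\dots,T\}$. Its \textit{cost} is
$$Z(F)=\sum_{t=1}^T\omega(F^{-1}(t))\ge T.$$
A \textit{gate} of \textit{width} $W\ge1$ for a band $(S,g,R)$ is a short function $\chi\colon S\to\{0,\dots,W\}$ that equals $0$ where $g\le\min R$ and equals $W$ where $g\ge\max R$. Its \textit{excess} is
$$\ex(\chi)=\sum_{0<t<W}\bigl(\omega(\chi^{-1}(t))-1\bigr).$$
The gate is \textit{good} if $W\ge r/4$ and $\ex(\chi)\le r/(8L)$.
\end{definition}

The two extreme fibers of a gate may be very large, and they are not counted. If $J$ is a set of $b\ge1$ integers strictly between $0$ and $W$, then
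\begin{equation}\label{eq:average}
\frac1b\sum_{t\in J}\omega(\chi^{-1}(t))\le1+\frac{\ex(\chi)}b.
\end{equation}
This is how we will choose translations. The first use is to join two layouts across a gate.

\begin{lemma}\label{lem:join}
Let $\chi$ be a good gate for $(S,g,R)$. Let $F^-$ and $F^+$ be layouts of $S^-$ and $S^+$ with $Z(F^-)+Z(F^+)\le r/8$. Then one can find a layout $F$ of $S$ that equals $F^-$ where $g\le\min R$ and satisfies
$$Z(F)\le(1+1/L)\bigl(Z(F^-)+Z(F^+)\bigr).$$
\end{lemma}

\begin{proof}
Let $T^\pm$ be the lengths of $F^\pm$, and put $T=T^-+T^+\le r/8$. For $s\in\{0,\dots,W-T-1\}$, define
$$F=\begin{cases}F^-&\text{where }g<\min R,\\\med(F^-,\ \chi-s,\ F^++T^-)&\text{where }g\in R,\\F^++T^-&\text{where }g>\max R.\end{cases}$$
Where $g=\min R$ we have $\chi-s\le0$, so $F=F^-$. Where $g=\max R$ we have $\chi-s>T$, so $F=F^++T^-$. Every edge in $S$ lies in one of the sets $\{g\le\min R\}$, $\{g\in R\}$ and $\{g\ge\max R\}$. Hence $F$ is a layout of length $T$.

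For $1\le t\le T$, let $X_t$ be the fiber over $t$ of $F^-$ if $t\le T^-$, and of $F^++T^-$ otherwise. Then $F^{-1}(t)\subseteq X_t\cup\chi^{-1}(t+s)$, and $0<t+s<W$. By \eqref{eq:submult},
$$Z(F)\le\sum_{t=1}^T\omega(X_t)\,\omega(\chi^{-1}(t+s)).$$
There are $W-T\ge r/8$ choices of $s$. By \eqref{eq:average}, the average of the right side over $s$ is at most $(1+1/L)\sum_t\omega(X_t)$. Take the best $s$.
\end{proof}

Layouts are thus built from gates. Conversely, we will build a gate from two narrower gates by placing a layout between them. For a band with $r=2^j$, define its \textit{margin}
$$\kappa(R)=r-\frac{\nu(R)}\Theta-\frac{3jr}L.$$
The first two terms are additive in $R$, and the last pays for the width lost at each of the $j$ scales. Note that $j\le4\lambda$.

\begin{proposition}\label{prop:main}
The following objects can be found.
\begin{enumerate}[(a)]
\item For every small set $S$, a layout of cost at most $100\max(1,M(S)/\Lambda)$.
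\item For every band with $r=2^j$ and $\kappa(R)>0$, a gate of width at least $\kappa(R)$ and excess at most $400jr/L^2$.
\end{enumerate}
In particular, a good gate can be found for every thin band.
\end{proposition}

\begin{proof}
A thin band has $\kappa(R)\ge r/2-12\lambda r/L\ge r/4$, and $400jr/L^2\le r/(8L)$. So the last statement follows from (b).

We prove (a) and (b) together by recursion. The \textit{size} of an instance is $M(S)$ in (a) and $2\Theta r$ in (b). Each instance will call at most three others, whose sizes are at most $0.96$ times its own. Instances of size at most $\Lambda$ make no calls, and all sizes are at most $2\Theta c^4$. The recursion therefore has depth $O(\log c)$ and makes polynomially many calls in total.

\emph{Part (a).} Let $m=M(S)$, and let $k$ be the least nonnegative integer with $0.96^km\le\Lambda$. Since $0.96^{70}<1/16$, we have $k\le70\lambda$. When $m\ge\Lambda/20$, we prove the sharper bound
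\begin{equation}\label{eq:sharper}
Z(F)\le60(1+1/L)^{2k}\,m/\Lambda,
\end{equation}
whose right side is at most $100m/\Lambda$.

If $m\le\Lambda$, take the layout of length $1$. Its cost is at most $3$ by \eqref{eq:linear}. This gives (a), and it gives \eqref{eq:sharper} when $m\ge\Lambda/20$.

If $m>\Lambda$, take the band from Lemma \ref{lem:balanced}. Its size is at most $2m/L$, so the recursion provides a good gate for it. Its sides have mass between $\Lambda/20$ and $0.96m$. By \eqref{eq:sharper}, they have layouts with
$$Z(F^-)+Z(F^+)\le60(1+1/L)^{2k-1}m/\Lambda\le200r/L\le r/8.$$
Lemma \ref{lem:join} now gives \eqref{eq:sharper} for $S$.

\emph{Part (b).} Since $\kappa(R)>0$, we have $\nu(R)<\Theta r$.

Suppose first that $r\le L^2$. Take $\chi=\med(0,g-\min R,r-1)$, which has width $r-1\ge\kappa(R)$. The fibers counted in its excess are fibers of $g$ over points of $R$. Their masses add up to at most $\nu(R)\le\Lambda$. By \eqref{eq:linear}, $\ex(\chi)\le2\nu(R)/\Lambda\le2r/L^2$.

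Suppose now that $r>L^2$, and put $b=r/L$, which is an integer. Split $R$ into its lower half $R_1$ and its upper half $R_2$. Then
\begin{equation}\label{eq:margin}
\kappa(R_1)+\kappa(R_2)=\kappa(R)+3b.
\end{equation}
If one half has margin at most $3b$, the other has margin at least $\kappa(R)$. A gate for that other half is also a gate for $R$, and we are done.

Otherwise both margins exceed $3b$. The recursion gives gates $\chi_i$ for $R_i$, $i=1,2$, with widths $W_i\ge\kappa(R_i)>3b$ and with
\begin{equation}\label{eq:halves}
\ex(\chi_i)\le200(j-1)r/L^2\le b.
\end{equation}
By \eqref{eq:overlap}, the set $g^{-1}(R)$ has mass at most $\Theta r$, which is half the size of the present instance. So (a) gives a layout $F$ of $g^{-1}(R)$, whose length $T$ satisfies
\begin{equation}\label{eq:filler}
T\le Z(F)\le100r/L^2\le b.
\end{equation}
For $p\in\{W_1-2b,\dots,W_1-b-1\}$ and $q\in\{0,\dots,b-1\}$, put $W=W_2+p-q$ and define
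$$\chi=\begin{cases}0&\text{where }g<\min R,\\\min(\chi_1,\ F+p)&\text{where }g\in R_1,\\\max(\chi_2+p-q,\ F+p)&\text{where }g\in R_2,\\W&\text{where }g>\max R.\end{cases}$$
The values of $F+p$ lie in $[p+1,p+T]$, where $p>0$ and $p+T<\min(W_1,W)$. It follows that $\chi=0$ where $g=\min R$, and $\chi=W$ where $g=\max R$. It also follows that $\chi=F+p$ where $g=\max R_1$ or $g=\min R_2$. Hence $\chi$ is short, and it is a gate for $R$. By \eqref{eq:margin}, its width satisfies $W\ge W_1+W_2-3b\ge\kappa(R)$.

Let $0<t<W$. The fiber $\chi^{-1}(t)$ is contained in
$$\begin{cases}\chi_1^{-1}(t)&\text{if }t\le p,\\F^{-1}(i)\cup\chi_1^{-1}(p+i)\cup\chi_2^{-1}(q+i)&\text{if }t=p+i\text{ with }1\le i\le T,\\\chi_2^{-1}(t-p+q)&\text{if }t>p+T.\end{cases}$$
No extreme fiber of $\chi_1$ or $\chi_2$ occurs in this list. By \eqref{eq:submult},
$$\ex(\chi)\le\ex(\chi_1)+\ex(\chi_2)+\sum_{i=1}^T\omega(F^{-1}(i))\,\omega(\chi_1^{-1}(p+i))\,\omega(\chi_2^{-1}(q+i)).$$
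Average over the $b$ choices of $p$ and, independently, over the $b$ choices of $q$. By \eqref{eq:average} and \eqref{eq:halves}, the average of the last sum is at most $4Z(F)$. For the best pair $(p,q)$, \eqref{eq:halves} and \eqref{eq:filler} give
$$\ex(\chi)\le400(j-1)r/L^2+400r/L^2=400jr/L^2.\qedhere$$
\end{proof}

Neighboring blocks may have very different masses. To join them, we need layouts that place a given light subset near the beginning.

\begin{lemma}\label{lem:early}
Let $S$ be small, let $Y\subseteq S$, and let $m'\ge\Lambda$ be given. Suppose that there is an integer $t$ such that $f_*\le t$ on $Y$ and $M(\{x\in S:f_*(x)\le t\})\le m'$. Then one can find a layout $F$ of $S$ such that
$$Z(F)\le200\max(1,M(S)/\Lambda)\quad\text{and}\quad F\le1600\,m'/\Lambda\ \text{ on }Y.$$
The same holds with $-f_*$ in place of $f_*$.
\end{lemma}

\begin{proof}
Let $m=M(S)$. If $m\le16m'$, the layout from Proposition \ref{prop:main}(a) has length at most $1600m'/\Lambda$, and we use it.

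Otherwise, take the band from Lemma \ref{lem:rooted}, and a good gate for it. The side $S^-$ contains $Y$, has mass at most $m/4$, and again satisfies the hypothesis. By recursion, it has a layout $F^-$ of cost at most $50m/\Lambda$ that obeys the required bound on $Y$. Proposition \ref{prop:main}(a) gives a layout $F^+$ of $S^+$ of cost at most $100m/\Lambda$. The sum of the two costs is at most $150m/\Lambda\le300r/L\le r/8$. Lemma \ref{lem:join} gives a layout of $S$ of cost at most $200m/\Lambda$ that equals $F^-$ on $Y$.

The recursion has $O(\log c)$ steps. The proof for $-f_*$ is identical.
\end{proof}

By \eqref{eq:pointwise}, every fiber of a layout given by Proposition \ref{prop:main}(a) or Lemma \ref{lem:early} has mass at most $K$. The same is true of every fiber of a good gate other than the two extreme ones. We now join these local maps into one function on $V$.

\begin{lemma}\label{lem:global}
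One can find a short function $f\colon V\to\ZZ$ such that, for every integer $t$, the fiber $f^{-1}(t)$ has mass at most $3K$ and the set $f^{-1}(\{t,t+1\})$ is narrow.
\end{lemma}

\begin{proof}
If $h$ takes fewer than $\Lambda$ values, then $V$ is narrow and small, and Proposition \ref{prop:main}(a) suffices. Otherwise we use the anchors, collars and blocks of Section \ref{sec:decomposition}. For each anchor $a$, put $u_a=\lceil2^{19}m_a/\Lambda\rceil$.

We first find, for each block $U_p$, a layout $F_p$ of some length $T_p$, with fibers of mass at most $K$, such that
\begin{equation}\label{eq:ends}
F_p\le u_{a_p}\ \text{ on }C_{a_p}\qquad\text{and}\qquad F_p>T_p-u_{a_{p+1}}\ \text{ on }C_{a_{p+1}}.
\end{equation}
A condition is omitted if its anchor is infinite. If $U_p$ has only one anchor $a$, use Proposition \ref{prop:main}(a). Then $T_p\le u_a$ by Lemma \ref{lem:blocks}(i), so \eqref{eq:ends} holds.

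Suppose that $U_p$ has two anchors $a<a'$, and that $m_a\le m_{a'}$. Let $t=\max f_*(C_a)$. By \eqref{eq:order}, the set $\{x\in U_p:f_*(x)\le t\}$ is contained in $C_a\cup V_{a+3}\cup f_*^{-1}(t)$. Its mass is at most $13m_a+8m_a+\theta\le22m_a$. Apply Lemma \ref{lem:early} with $Y=C_a$ and $m'=22m_a$. The resulting layout satisfies the first condition in \eqref{eq:ends}. It satisfies the second because $T_p\le200\cdot2^{11}m_{a'}/\Lambda\le u_{a'}$. If instead $m_a>m_{a'}$, argue in the same way with $-f_*$ and $Y=C_{a'}$, and replace the resulting layout $F$ by $T_p+1-F$.

Next, for each anchor $a$, take a good gate $\chi_a$ for the band of Lemma \ref{lem:blocks}(iii). By \eqref{eq:scale}, its width satisfies
$$W_a\ge\frac{Lm_a}{8\Lambda}\ge2^{21}\frac{m_a}\Lambda\ge2u_a+1.$$

Put $\tau_p=T_0+\dots+T_{p-1}$ and $\widetilde F_p=F_p+\tau_p$, so that $\widetilde F_p$ takes values in $(\tau_p,\tau_{p+1}]$. For $1\le p\le k$ and $a=a_p$, put $\widetilde\chi_a=\chi_a+\tau_p-u_a$. On $C_a$, \eqref{eq:ends} gives
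\begin{equation}\label{eq:inside}
\tau_p-u_a<\widetilde F_{p-1}<\widetilde F_p<\tau_p-u_a+W_a.
\end{equation}
The two outer terms are the extreme values allowed for $\widetilde\chi_a$. Define
$$f=\med(\widetilde F_{p-1},\ \widetilde\chi_{a_p},\ \widetilde F_p)\quad\text{on }C_{a_p}.$$
A vertex that lies in no collar belongs to exactly one block $U_p$, and there we set $f=\widetilde F_p$.

By \eqref{eq:inside}, $f=\widetilde F_{p-1}$ on $V_{a_p-2}$ and $f=\widetilde F_p$ on $V_{a_p+2}$. So $f=\widetilde F_p$ on the union of the sets $V_j$ with $a_p+2\le j\le a_{p+1}-2$. Every edge lies in one of these unions or in a collar. Hence $f$ is short.

Let $\tau_p<t\le\tau_{p+1}$. Then $f^{-1}(t)\subseteq U_p$. Moreover, $f^{-1}(t)$ is covered by one fiber of $F_p$ and at most one fiber of each of the gates belonging to the anchors of $U_p$. By \eqref{eq:inside}, extreme fibers of the gates are not needed. So $M(f^{-1}(t))\le3K$. Two consecutive fibers of $f$ lie in two consecutive blocks, whose union is narrow by Lemma \ref{lem:blocks}(ii).
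\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be the function from Lemma \ref{lem:global}. Since $G$ is connected, the values of $f$ are consecutive integers. By Lemma \ref{lem:mass}(iii), each nonempty fiber lies in a subtree with at most $8K$ edges. List the fiber in depth-first order along this tree. The distances between successive vertices in this list add up to at most $16K$.

Concatenate the lists in increasing order of $f$, obtaining an enumeration $x_1,\dots,x_n$ of $V$. Define
$$\psi(x_i)=\sum_{1\le j<i}d(x_j,x_{j+1}).$$
The triangle inequality gives $|\psi(x)-\psi(x')|\ge d(x,x')$ for all $x,x'\in V$.

The two ends of an edge lie in the same fiber of $f$ or in consecutive fibers. The step from one fiber to the next has length at most $2K$, by Lemma \ref{lem:basic}(iv). So $\psi$ changes by at most $16K+2K+16K$ along each edge, and therefore
$$d(x,x')\le|\psi(x)-\psi(x')|\le34K\,d(x,x')\quad\text{for all }x,x'\in V.$$

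So far the algorithm was given $c$, $v_0$ and $P$. To remove this assumption, run it for every integer $c$ with $c_0\le c\le c_0+2n$ and every ordered pair $(v_0,v_1)$ of vertices, taking for $P$ any geodesic between them. Abandon a run if one of its steps fails or if it exceeds the polynomial time bound established above. Among the embeddings produced, return one of least distortion. One of the runs has $c=\max(c_0,\lceil c(G)\rceil)$ and uses the two extreme vertices of an optimal embedding. That run succeeds, and its distortion is at most
$$34K=34cL^5=O\bigl(c(G)\log^5(2c(G))\bigr).\qedhere$$
\end{proof}

\end{document}
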